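\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand\ge{\geqslant}
\renewcommand\le{\leqslant}
\renewcommand\P{\mathbb P}
\newcommand\B{\mathbb B}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\OO{\mathcal O}
\newcommand\HH{\mathcal H}
\newcommand\EE{\mathcal E}
\newcommand\gen[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title{Simply connected threefolds at bounded distance\\ from the Miyaoka--Yau bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
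\maketitle

\begin{abstract}
A smooth complex projective threefold with ample canonical class satisfies
$3K^3\le 8K\cdot c_2$, and equality characterizes quotients of the ball.
We prove that for simply connected threefolds this inequality is optimal up to
an additive constant. We construct infinitely many such threefolds, of unbounded
volume, whose three Chern numbers differ by fixed amounts from those of a ball
quotient.
\end{abstract}

\section*{Introduction}

For a smooth complex projective threefold $X$ with ample canonical class, we
consider the integer
\[
   \delta(X)=8\,K_X\cdot c_2(X)-3\,K_X^3 .
\]
Yau proved in \cite{Yau} that $\delta(X)\ge0$, with equality exactly when the
universal cover of $X$ is the ball. In that case Hirzebruch's proportionality
theorem \cite{Hir58} gives
$(c_1^3,\,c_1c_2,\,c_3)=\chi(\OO_X)\cdot(64,24,4)$.
A simply connected threefold therefore has $\delta(X)>0$, and the problem is to
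decide how close it can come to equality. We show that $\delta(X)$ can stay
constant while $K_X^3$ tends to infinity.

For surfaces the corresponding inequality is $c_1^2\le3c_2$. Roulleau and
Urz\'ua proved in \cite{RU} that the ratio $c_1^2/c_2$ of a simply connected
surface of general type can be arbitrarily close to $3$. They use root covers
branched along curves derived from Hirzebruch's arrangements of elliptic curves
\cite{Hir84}, and their theorem concerns the ratio, not the difference
$3c_2-c_1^2$. The geography of threefolds was studied by Hunt \cite{Hunt}, and
root covers of threefolds by Torres-Nova \cite{TN}. We know of no published
analogue of the Roulleau--Urz\'ua theorem in dimension three.

We start from the Deligne--Mostow lattice with weights
$\frac1{12}(3,3,3,5,5,5)$. One of the cross-ratios on its quotient has three
special fibres, each with two components of orbifold orders $3$ and $6$.
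As a result, a suitable smooth ball quotient $Y$ is fibred over the
equianharmonic elliptic curve $E=\C/\Z[\omega]$, where $\omega=e^{2\pi i/3}$.
Pulling back by multiplication by $3m$ on $E$ makes the volume large at no cost
to $\delta$. Dividing by an automorphism of order $3$ makes the base rational
and changes only three fibres. Finally, twisting the family by complex
reflections at a fixed number of further fibres makes the fundamental group
finite. This leads to the following statement.

\begin{introtheorem}\label{thm:family}
There are a smooth compact three-dimensional ball quotient $Y$ and integers
$b_1,b_2,b_3,d$ with the following property. For every $m\ge1$ there is a smooth
projective threefold $X_m$ with ample canonical class, whose fundamental group
has order at most $d$, and such that
\[
\begin{aligned}
   c_1^3(X_m)&=3m^2\,c_1^3(Y)+b_1,\\
   c_1c_2(X_m)&=3m^2\,c_1c_2(Y)+b_2,\\
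   c_3(X_m)&=3m^2\,c_3(Y)+b_3 .
\end{aligned}
\]
\end{introtheorem}

Passing to universal covers, we obtain our main result.

\begin{introtheorem}\label{thm:main}
There is a sequence of simply connected smooth projective threefolds with ample
canonical class along which $K^3$ tends to infinity, while
\[
   8\,K\cdot c_2-3\,K^3\qquad\text{and}\qquad c_1c_2-6\,c_3
\]
are both constant.
\end{introtheorem}

Thus no inequality $\delta(X)\ge\psi(K_X^3)$ with $\psi(v)\to\infty$ holds for
simply connected threefolds, however slowly $\psi$ grows. In terms of ratios,
$c_1^3/c_1c_2$ tends to $8/3$ along our sequence with an error of order $1/K^3$.
Since $\delta(X)$ is a positive integer, no smaller order is possible.

Several of the tools have a history of their own. Base change of a fibred ball
quotient was used in the geography of surfaces by Sommese \cite{Som}, and
forgetful maps on Deligne--Mostow quotients were studied by Deraux \cite{Der}.
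A two-dimensional ball quotient with an automorphism of order $3$ and a
fibration over $E$ is the Cartwright--Steger surface \cite{CKY}. Our positivity
estimate follows the method of Hwang and To \cite{HT99,HT02}.

Section~\ref{sec:ball} constructs $Y$ and its fibration, and establishes the
properties of its reflections that we need. In Section~\ref{sec:threefolds} we
define the threefolds $X_m$, study their canonical classes, fundamental groups
and Chern numbers, and deduce Theorems~\ref{thm:family} and~\ref{thm:main}.

\section{A ball quotient fibred over the equianharmonic curve}
\label{sec:ball}

Give six points $x_1,\dots,x_6\in\P^1$ the weights
\[
   \mu_1=\mu_2=\mu_3=\tfrac3{12},\qquad \mu_4=\mu_5=\mu_6=\tfrac5{12}.
\]
The sextuple is \emph{stable} if the total weight placed at any point of $\P^1$
is less than $1$. No subset of the weights has sum $1$, so the stable sextuples
modulo $\PGL_2$ form a smooth projective threefold $M$. Let $D_{ij}\subset M$ be
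the divisor $x_i=x_j$, and let $M^\circ$ be the complement of these fifteen
divisors. The number $k_{ij}=(1-\mu_i-\mu_j)^{-1}$ equals $2$, $3$ or $6$
according as none, one or both of $i,j$ belong to $\{4,5,6\}$.

Put $k=\Q(e^{2\pi i/12})$ and $k_0=\Q(\sqrt3)$, so that $k=k_0(\sqrt{-1})$, and
let $O$ be the ring of integers of $k$. Since the $k_{ij}$ are integers, the
theory of Deligne and Mostow applies.

\begin{theorem}[{\cite[(2.21), (10.19), (11.4) and \S12]{DM}}]\label{thm:DM}
There is a cocompact lattice $\Gamma\subset\PU(3,1)$, acting on the
three-dimensional ball $\B$, with the following properties.
\begin{itemize}
\item[\rm a)]
$\B/\Gamma\cong M$. The quotient map $\pi:\B\to M$ is unramified over $M^\circ$
and has ramification index $k_{ij}$ over $D_{ij}$.
\item[\rm b)]
There is a Hermitian form $\gen{\ ,\ }$ on $k^4$ which has signature $(3,1)$ at
the given real place of $k_0$ and is definite at the other, and $\B$ is the set
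of its negative lines in $\C^4$. There is an $O$-lattice $\Lambda\subset k^4$
such that every element of $\Gamma$ is induced by a unitary automorphism of
$\Lambda$.
\end{itemize}
\end{theorem}

The form is definite at the second place because the fractional parts of the
$5\mu_i$ are $\frac1{12}(3,3,3,1,1,1)$, whose sum is $1$.

By an \emph{$\omega$-reflection} we mean an automorphism of $\B$ induced by a
unitary map that multiplies a positive vector $e$ by $\omega$ and fixes
$e^\perp$. Its fixed locus, the \emph{mirror}, is a two-dimensional ball, and it
acts on the normal bundle of the mirror by $\omega$. If $k_{ij}=3$, then every
irreducible component of $\pi^{-1}(D_{ij})$ is the mirror of an
$\omega$-reflection in $\Gamma$.

\paragraph{The cross-ratio.}
Any three of the points $x_3,x_4,x_5,x_6$ have total weight greater than $1$, so
no three of them coincide in a stable sextuple. Their cross-ratio is therefore a
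morphism $f:M\to\P^1$. Its fibres over $0,1,\infty$ are the reduced divisors
\begin{equation}\label{eq:special}
   D_{34}+D_{56},\qquad D_{35}+D_{46},\qquad D_{36}+D_{45}.
\end{equation}
If $x_3,\dots,x_6$ are distinct, then every choice of $x_1,x_2$ is stable, since
$\mu_1+\mu_2+\mu_j\le\frac{11}{12}$ for $j\ge3$. Hence all the other fibres of
$f$ are copies of $\P^1\times\P^1$, with coordinates $(x_1,x_2)$.

Regard $t=f\circ\pi$ as a meromorphic function on $\B$. The ramification indices
of $\pi$ over the two components of each divisor in \eqref{eq:special} are $3$
and $6$. The divisor of $t(t-1)$ is thus divisible by $3$, and as $\B$ is simply
connected, there is a meromorphic function $w$ on $\B$ with
\begin{equation}\label{eq:w}
   w^3=t(t-1).
\end{equation}
The group $\Gamma$ acts on $w$ through a character
$\theta:\Gamma\to\gen\omega$.

\paragraph{Reflections and congruences.}
Let $\Gamma(n)$ consist of the elements of $\Gamma$ that are induced by a
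unitary automorphism of $\Lambda$ congruent to the identity modulo $n$. It is a
normal subgroup of finite index. A unitary scalar preserving $\Lambda$ is a root
of unity in $k$, by Kronecker's theorem. Every element of $\Gamma$ therefore has
only finitely many lifts, and a given nontrivial element lies outside
$\Gamma(n)$ for all large $n$.

We want the automorphism induced by an $\omega$-reflection on $\B/\Gamma(n)$ to
act as a reflection at \emph{all} of its fixed points. Comparing eigenvalues is
not enough for this, because a unitary map with eigenvalues $1,1,1,\omega$ has an
isolated fixed point in $\B$ if its $\omega$-eigenvector is negative.

\begin{lemma}\label{lem:congruence}
There is an integer $n_0$ such that the following holds for every positive
multiple $n$ of $n_0$. If $r\in\Gamma$ is an $\omega$-reflection and
$\gamma\in r\,\Gamma(n)$ satisfies $\gamma^3=1$, then $\gamma$ is an
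$\omega$-reflection.
\end{lemma}

\begin{proof}
A cocompact lattice has finitely many conjugacy classes of elements of finite
order, so we may fix $r$. A lift of $r$ to $\Lambda$ has eigenvalues
$\lambda,\lambda,\lambda,\lambda\omega$. The triple eigenvalue $\lambda$ lies in
$O$ and satisfies $\lambda\bar\lambda=1$. Dividing by it, we obtain a lift
$\tilde r$ with eigenvalues $1,1,1,\omega$.

Assume that $18$ divides $n$, and choose a lift $\tilde\gamma\equiv\tilde r$
modulo $n$. Then $\tilde\gamma^3$ is a root of unity congruent to $1$ modulo
$n$, so $\tilde\gamma^3=1$. The eigenprojectors
$\frac13(1+\omega^{-j}\tilde\gamma+\omega^{-2j}\tilde\gamma^2)$ differ from
those of $\tilde r$ by elements of $\frac n3\End(\Lambda)$. Their traces are
integers between $0$ and $4$, so corresponding projectors have equal ranks.
Hence $\tilde\gamma$ also has eigenvalues $1,1,1,\omega$.

Let $e,e'\in k^4$ be $\omega$-eigenvectors of $\tilde r$ and $\tilde\gamma$, and
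let $P,P'$ be the corresponding orthogonal projectors. The number
\begin{equation}\label{eq:tau}
   \tau=\tr(PP')=\frac{\gen{e,e'}\gen{e',e}}{\gen{e,e}\gen{e',e'}}\in k_0
\end{equation}
satisfies $\tau-1=\tr\bigl(P(P'-P)\bigr)\in\frac n9\,O$. In particular
$\tau\ne0$. As $e$ is positive, it remains to prove that $\tau>0$.

Let $S$ be the finite set of primes of $k_0$ that divide $6$ or at which
$\Lambda$ is not self-dual. If $n$ is sufficiently divisible, then $\tau$ is a
square in the completion at every $v\in S$, and so it is a local norm from $k$.
Let $v\notin S$ be a finite prime. Then $P$ and $P'$ preserve the completed
lattice $\Lambda_v$. Their images are orthogonal direct summands of rank one of
a self-dual lattice, so each is generated by a vector whose Hermitian norm is a
unit. Computing \eqref{eq:tau} with these generators shows that $\tau$ is a norm
times a unit. Since $k/k_0$ is unramified at $v$, it is a local norm. At the
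second real place the form is definite, so $\tau$ is positive there.

By Hilbert's reciprocity law, $\tau$ is a local norm at the one remaining place
as well. This means that $\tau>0$.
\end{proof}

\paragraph{Distant mirrors.}
The next lemma uses a singular potential supported in a tube, in the manner of
\cite{HT99,HT02}.

\begin{lemma}\label{lem:tubes}
There is a constant $\ell>0$ with the following property. Let $Y$ be a smooth
compact quotient of $\B$ by a torsion-free lattice. Let $R\subset Y$ be a
reduced divisor whose preimage in $\B$ is a union of totally geodesic
two-dimensional balls at pairwise distance greater than $\ell$. Then $K_Y-4R$ is
ample and $\OO_R(-R)$ is nef.
\end{lemma}

\begin{proof}
Choose coordinates $z=(z',z_3)$ on the unit ball in which one of the balls is
$\{z_3=0\}$. Write $dd^c=\frac i{2\pi}\partial\bar\partial$ and
\[
   a=-\log(1-|z|^2),\qquad a'=-\log(1-|z'|^2),\qquad \Omega=dd^ca .
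\]
The form $4\Omega$ represents $c_1(K_Y)$. The function
\[
   x=a-a'=\log\Bigl(1+\frac{|z_3|^2}{1-|z|^2}\Bigr)
\]
is plurisubharmonic, and it is an increasing unbounded function of the distance
to $\{z_3=0\}$. Thus $dd^ca'$ and $dd^cx$ both lie between $0$ and $\Omega$.
Moreover $i\partial a\wedge\bar\partial a\le i\partial\bar\partial a$, and
likewise for $a'$. So $\partial x$ and $dd^cx$ are bounded with respect to
$\Omega$.

Put $u=\log(1-e^{-x})=\log|z_3|^2+a'$. Then $dd^cu=[z_3=0]+dd^ca'$. Fix a smooth
function $\eta$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and
for $\rho\ge1$ let $u_\rho=\eta(x-\rho)\,u$. On the interval
$\rho\le x\le\rho+1$, the first two derivatives of $u_\rho$ with respect to $x$
are $O(e^{-\rho})$. For a sufficiently large absolute constant $\rho$ we get
\[
   dd^cu_\rho=[z_3=0]+\beta,\qquad
   \beta\ \text{smooth},\quad \beta\ge-\tfrac12\Omega,
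\]
and $\beta=dd^ca'\ge0$ near $\{z_3=0\}$.

Choose $\ell$ so that the tubes $\{x\le\rho+1\}$ around balls at distance
greater than $\ell$ are disjoint. The sum of the functions $u_\rho$ over all the
balls descends to $Y$. It shows that $c_1(\OO_Y(-R))$ is represented by a smooth
form that is at least $-\frac12\Omega$ everywhere and is semipositive near $R$.
Both assertions follow.
\end{proof}

By cocompactness, only finitely many conjugacy classes in $\Gamma$ contain an
element that moves some point by at most $2\ell$. Fix a multiple $n$ of $n_0$
such that $\Gamma(n)$ contains no nontrivial element of this kind. In
particular $\Gamma(n)$ is torsion-free. For the rest of the paper we put
\[
   \Gamma'=\Gamma(n)\cap\ker\theta,\qquad Y=\B/\Gamma',\qquad H=\Gamma/\Gamma'.
\]
Then $Y$ is a smooth projective threefold with ample canonical class, and
$Y/H=M$.

\begin{proposition}\label{prop:mirrors}
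Let $h\in H$ be the image of an $\omega$-reflection. The fixed locus of $h$ on
$Y$ is a smooth divisor $R_h$, on whose normal bundle $h$ acts by $\omega$. The
class $K_Y-4R_h$ is ample, and $\OO_{R_h}(-R_h)$ is nef.
\end{proposition}

\begin{proof}
The preimage of the fixed locus is the union of the fixed loci of the lifts
$\gamma\in\Gamma$ of $h$. If such a lift has a fixed point, then so does
$\gamma^3\in\Gamma'$, whence $\gamma^3=1$. By Lemma~\ref{lem:congruence},
$\gamma$ is an $\omega$-reflection. If two of these lifts $\gamma,\gamma'$ have
mirrors at distance at most $\ell$, then $\gamma^{-1}\gamma'\in\Gamma'$ has
minimal displacement at most $2\ell$, so $\gamma=\gamma'$. Now apply
Lemma~\ref{lem:tubes}.
\end{proof}

\paragraph{The fibration.}
Let $g:Y\to E$ be the Stein factorization of $Y\to M\to\P^1$. The group $H$ acts
on the curve $E$. Let $h_0\in H$ be the image of one $\omega$-reflection with
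mirror over $D_{34}$. Let $\HH\subset H$ be the set of images of all
$\omega$-reflections with mirror over one of the six divisors
\[
   D_{ij},\qquad i\in\{1,2\},\quad j\in\{4,5,6\}.
\]
This set is invariant under conjugation, so it generates a normal subgroup $N$
of $H$.

\begin{proposition}\label{prop:fibration}\
\begin{itemize}
\item[\rm a)]
The curve $E$ has genus one, and every fibre of $g$ has a component of
multiplicity one.
\item[\rm b)]
There is an identification $E=\C/\Z[\omega]$ under which $h_0$ acts as
multiplication by $\omega$ and fixes pointwise a component of multiplicity one
of $g^{-1}(0)$.
\item[\rm c)]
For $h\in\HH$ the divisor $R_h$ dominates $E$. The group $N$ acts trivially on
$E$.
\end{itemize}
\end{proposition}

\begin{proof}
As $f$ has connected fibres, $E/H=\P^1$. The ramification index of this Galois
cover over a point divides the multiplicity of every component of the
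corresponding fibre of $Y\to\P^1$. Away from $0,1,\infty$ these multiplicities
are $1$, and over $0,1,\infty$ they are $3$ and $6$. On the other hand, the
function $w$ of \eqref{eq:w} descends to $Y$. Being algebraic over $\C(t)$, it
is a function on $E$, so the ramification indices over $0,1,\infty$ are
divisible by $3$. They are therefore equal to $3$, and the Riemann--Hurwitz
formula shows that $E$ has genus one. The divisors above $D_{34}$, $D_{35}$ and
$D_{36}$ have multiplicity one in the fibres of $g$. Since $H$ is transitive on
each fibre of $E\to\P^1$, this proves a).

The mirror used to define $h_0$ maps onto a component of multiplicity one of a
fibre $g^{-1}(o)$. At a general point of this component, $dg$ identifies the
normal line with $T_oE$. Hence $h_0$ fixes $o$ and acts on $T_oE$ by $\omega$.
Taking $o$ as the origin gives b). Finally, the six divisors used to define
$\HH$ dominate $\P^1$, which gives c).
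\end{proof}

Fix a finite set $\Sigma\subset E$, containing all points above $0,1,\infty$,
such that $g$ and its restrictions to the divisors $R_h$, $h\in\HH$, are smooth
over $E\setminus\Sigma$. Parallel transport for an $N$-invariant connection
identifies the fibres over $E\setminus\Sigma$ with each other by $N$-equivariant
diffeomorphisms.

\begin{proposition}\label{prop:finite}
Let $F$ be a fibre of $g$ over $E\setminus\Sigma$, and let $J\subset\pi_1(F)$ be
the subgroup generated by the kernels of the maps
\[
   \pi_1(F)\longrightarrow\pi_1(F/\gen h),\qquad h\in\HH .
\]
Then $J$ has finite index in $\pi_1(F)$, and this index does not depend on $F$.
\end{proposition}

\begin{proof}
The last assertion follows from the equivariant identifications above. Let $H_0$
be the stabilizer of $F$ in $H$. The map $F\to F/H_0=\P^1\times\P^1$ is a Galois
cover with group $H_0$. It is branched with index $3$ along the six lines
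$x_i=x_j$ with $i\le2$ and $j\ge4$, and with index $2$ along the diagonal and
the two lines $x_1=x_3$, $x_2=x_3$.

Let $\Pi$ be the group of all lifts of elements of $H_0$ to the universal cover
$\tilde F$. It is an extension of $H_0$ by $\pi_1(F)$, and it is a quotient of
the fundamental group of the complement of the nine branch curves. Let
$\mathcal S\subset\Pi$ be the set of lifts of elements of $\HH$ that have a
fixed point on $\tilde F$. These elements have order $3$, and they generate a
normal subgroup $\Pi_3$. This subgroup contains the images of all meridians of
the first six lines. Placing $x_3$ at infinity, we see that $\Pi/\Pi_3$ is a
quotient of
\[
   \pi_1\bigl(\{(x_1,x_2)\in\C^2: x_1\ne x_2\}\bigr)=\Z .
\]
The generator is a meridian of the diagonal, and its image in $\Pi$ has order
$2$. Hence $[\Pi:\Pi_3]\le2$.

Let $J'$ be generated by the elements $s^{-1}s'$, where $s,s'\in\mathcal S$ lift
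the same element of $\HH$. It is normal in $\Pi$ and contained in $\pi_1(F)$.
By Armstrong's theorem \cite{Arm}, $\pi_1(F/\gen h)$ is the preimage of $\gen h$
in $\Pi$ modulo the subgroup generated by its elements with fixed points.
Therefore $J'\subset J$.

The image of $\mathcal S$ in $\Pi_3/J'$ is a finite generating set which is
invariant under conjugation and consists of elements of finite order. A group
with such a generating set is finite, by Dietzmann's lemma \cite[14.5.7]{Rob}.
So $J'$ has finite index in $\Pi$, and $J$ has finite index in $\pi_1(F)$.
\end{proof}

We denote this index by $d$.

\section{The twisted threefolds and their invariants}
\label{sec:threefolds}

Let $G=N\gen{h_0}\subset H$. By Proposition~\ref{prop:fibration}, it acts on $E$
through $G/N\cong\Z/3$. The quotient map
\[
   E\longrightarrow B=E/\gen{h_0}\cong\P^1
\]
is a triple cover with three branch points. Its ramification points are the
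fixed points of multiplication by $\omega$, which are $3$-torsion points (see
for instance \cite[Section~1]{BHRS}).

Form a list of elements of $G$ by writing $h_0$ three times, and then each
element of $\HH$ six times in a row. All entries have order $3$, they generate
$G$, and their product is $1$. Attach the first three entries to the three
branch points of $E\to B$. Attach the remaining $6|\HH|$ entries to distinct
points of $B$ outside the image of the countable set
\[
   \{\,y\in E : 3my\in\Sigma\ \text{for some}\ m\ge1\,\}.
\]
Riemann's existence theorem gives a connected $G$-cover $C\to B$ with these
branch data. Explicitly, if $c\in C$ is a ramification point, then its
stabilizer has order $3$, and the generator $h_c$ which acts on $T_cC$ by
$\omega$ is conjugate to the corresponding entry of the list. Every conjugate
occurs above the given branch point.

Let $C_1\subset C$ be the set of points above the first three branch points, and
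$C_2$ the set of points above the others. Then
\begin{equation}\label{eq:count}
   |C_1|=|G|,\qquad |C_2|=2\,|\HH|\,|G|\ge2\,|C_1| .
\end{equation}
The cyclic covers $C/N\to B$ and $E\to B$ have the same branch data, so we may
identify them. The map $C\to C/N=E$ is ramified exactly at $C_2$, with index
$3$. For $m\ge1$ let
\[
   \varphi_m:\ C\longrightarrow C/N=E\xrightarrow{\ 3m\ }E .
\]
This map is $G$-equivariant and has degree $9m^2|N|=3m^2|G|$. Its ramification
divisor is $2\sum_{c\in C_2}c$, and
\[
   \varphi_m(C_1)=\{0\},\qquad \varphi_m(C_2)\cap\Sigma=\emptyset .
\]
Note that $C$, the sets $C_1,C_2$ and the elements $h_c$ do not depend on $m$.

\paragraph{The construction.}
Let $W=Y\times_EC$ be the fibre product with respect to $\varphi_m$. Let
$p:W\to Y$ be the projection, which is finite, and let $F_c$ be the fibre of $W$
over $c\in C$. The threefold $W$ is connected. It is smooth because $g$ is
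smooth over the critical values of $\varphi_m$. The diagonal action of $G$ on
$W$ is free outside the fibres over $C_1\cup C_2$, and
Proposition~\ref{prop:mirrors} describes it along these fibres.

\begin{itemize}
\item
Let $c\in C_1$. Then $p$ is \'etale near $F_c$. The divisor $R_{h_c}$ lies over
the three fixed points of $h_c$ on $E$, so its part over $0$ is a union of
connected components. We denote the copy of this part in $F_c$ by $R_c$. Near
$F_c$, the element $h_c$ acts as a reflection along $R_c$ and has no other fixed
points.
\item
Let $c\in C_2$. Then $h_c\in\HH$ and $F_c$ is smooth. The fixed locus of $h_c$
near $F_c$ is the nonempty smooth curve $Z_c$ in which $F_c$ meets
$p^{-1}(R_{h_c})$ transversally. Its conormal bundle is
\begin{equation}\label{eq:conormal}
   \OO_{Z_c}\oplus\OO_{Z_c}(-p^*R_{h_c}),
\end{equation}
and $h_c$ acts on both normal directions by $\omega$.
\end{itemize}

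Let $b:\tilde W\to W$ be the blow-up of all the curves $Z_c$. Let $\EE_c$ be the
exceptional divisor over $Z_c$, and put $\EE=\sum\EE_c$. For $c\in C_2$ the
element $h_c$ acts on $\tilde W$ as a reflection along $\EE_c$. Every nontrivial
stabilizer on $\tilde W$ is now generated by a reflection, so
\[
   X_m=\tilde W/G
\]
is a smooth projective threefold. We have a commutative diagram
\[
\renewcommand\arraystretch{1.4}
\begin{array}{ccccccc}
   X_m & \stackrel{q}{\longleftarrow} & \tilde W &
   \stackrel{b}{\longrightarrow} & W & \stackrel{p}{\longrightarrow} & Y\\
   \big\downarrow && \big\downarrow && \big\downarrow &&
   \phantom{\scriptstyle g}\big\downarrow{\scriptstyle g}\\
   B & \longleftarrow & C & = & C & \stackrel{\varphi_m}{\longrightarrow} & E
\end{array}
\]

\paragraph{The canonical class.}
Put $A=b^*p^*K_Y$. We have $K_W=p^*K_Y+2\sum_{c\in C_2}F_c$ and
$K_{\tilde W}=b^*K_W+\EE$, while the ramification divisor of $q$ is
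$2\EE+2\sum_{c\in C_1}R_c$. Therefore
\begin{equation}\label{eq:canonical}
   q^*K_{X_m}=A+V,\qquad
   V=\sum_{c\in C_2}(2\,b^*F_c-\EE_c)-2\sum_{c\in C_1}R_c .
\end{equation}

\begin{proposition}\label{prop:ample}
The canonical class of $X_m$ is ample.
\end{proposition}

\begin{proof}
Since $p^*K_Y$ is ample, there is a rational number $0<\varepsilon<1$ for which
$\frac12A-\varepsilon\EE$ is ample. As $q$ is finite, it suffices by
\eqref{eq:canonical} to prove that
\[
   L=\tfrac12A+V+\varepsilon\EE
\]
is nef. Let $T\subset\tilde W$ be an irreducible curve.

Suppose that $T$ dominates $C$, with degree $\nu$. The divisors $\EE_c$,
$b^*F_c-\EE_c$ and $b^*F_c-R_c$ are effective and do not contain $T$. Hence
$0\le\EE_c\cdot T\le\nu$ and $R_c\cdot T\le\nu$. By \eqref{eq:count},
\[
   V\cdot T\ge\bigl(|C_2|-2|C_1|\bigr)\,\nu\ge0,
\]
and so $L\cdot T\ge0$.

Suppose now that $T$ lies over a point $c\in C$. If $c\notin C_1\cup C_2$, then
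$L\cdot T=\frac12A\cdot T>0$. If $c\in C_1$, then $L$ restricts on $F_c$ to the
pullback of $\frac12(K_Y-4R_{h_c})$, which is ample by
Proposition~\ref{prop:mirrors}. If $c\in C_2$, then $T$ lies in the strict
transform of $F_c$ or in $\EE_c$. The strict transform is isomorphic to $F_c$,
and $L$ restricts on it to the pullback of
\[
   \tfr\relax
   \tfrac12K_Y-(1-\varepsilon)R_{h_c}.
\]
This is a positive combination of $K_Y$ and $K_Y-4R_{h_c}$, so it is ample. On
$\EE_c$ the class $L$ restricts to $\frac12A-(1-\varepsilon)\EE_c$. Here
$-\EE_c|_{\EE_c}$ is the tautological class of the bundle \eqref{eq:conormal},
which is nef by Proposition~\ref{prop:mirrors}. In all cases $L\cdot T\ge0$.
\end{proof}

\paragraph{The fundamental group.}
We use the following case of \cite[Lemma~1.5]{Nori}. Suppose that a smooth
projective variety is fibred over $\P^1$ with connected fibres, and that every
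fibre has a component of multiplicity one. Then the fundamental group of a
general fibre surjects onto that of the total space.

\begin{proposition}\label{prop:pi1}
The group $\pi_1(X_m)$ is finite, of order at most $d$.
\end{proposition}

\begin{proof}
We first check the hypothesis on multiplicities for $X_m\to B$. Away from the
branch points of $C\to B$, the fibres are isomorphic to fibres of $g$, and
Proposition~\ref{prop:fibration}~a) applies. Above each branch point, a fibre of
$\tilde W\to C$ has a component of multiplicity one which is fixed pointwise by
$h_c$. For $c\in C_2$ this is any component of $\EE_c$, and for $c\in C_1$ it is
provided by Proposition~\ref{prop:fibration}~b). A local coordinate on $B$
vanishes to order $3$ along such a component, and $q$ has ramification index $3$
there. Its image in $X_m$ therefore has multiplicity one.

It follows that $\pi_1(F)\to\pi_1(X_m)$ is surjective, where $F=F_{c_0}$ for a
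general point $c_0\in C$. Given $h\in\HH$, choose $c\in C_2$ with $h_c=h$. The
map from $F_c$ to $X_m$, obtained by identifying $F_c$ with its strict
transform, factors through $F_c/\gen h$. Hence the kernel of
$\pi_1(F_c)\to\pi_1(F_c/\gen h)$ maps trivially to $\pi_1(X_m)$.

Join $c_0$ to $c$ by a path in $C\setminus\varphi_m^{-1}(\Sigma)$. Parallel
transport along its image in $E$ gives an $N$-equivariant diffeomorphism
$F\cong F_c$, where $N$ acts on each of them as on a fibre of $g$. Under this
diffeomorphism the two inclusions into $W$ are homotopic. Since $b$ induces an
isomorphism of fundamental groups, the kernel of $\pi_1(F)\to\pi_1(F/\gen h)$
also maps trivially to $\pi_1(X_m)$. This holds for every $h\in\HH$. Thus
$\pi_1(X_m)$ is a quotient of $\pi_1(F)/J$, which has order $d$ by
Proposition~\ref{prop:finite}.
\end{proof}

\paragraph{The Chern numbers.}
For $c\in C_1$, the surface $R_c$ and its normal bundle do not depend on $m$.
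For $c\in C_2$, the pair $(F_c,Z_c)$ varies with $m$, but only within a smooth
family over the connected curve $E\setminus\Sigma$. The numerical invariants of
these pairs are therefore independent of $m$ as well.

\begin{proposition}\label{prop:chern}
For each of the Chern numbers $c_I=c_1^3,\ c_1c_2,\ c_3$, the difference
$c_I(X_m)-3m^2c_I(Y)$ is independent of $m$.
\end{proposition}

\begin{proof}
By \eqref{eq:canonical} we have $|G|\,K_{X_m}^3=(A+V)^3$, and
$A^3=3m^2|G|\,K_Y^3$. The summands of $V$ have disjoint supports, so their
contributions add. A point $c\in C_1$ contributes
\[
   (A-2R_c)^3-A^3=-6A^2R_c+12AR_c^2-8R_c^3 .
\]
This can be computed on $Y$, because $p$ is \'etale near $F_c$. A point
$c\in C_2$ contributes
\[
   (A+2\,b^*F_c-\EE_c)^3-A^3=6K_{F_c}^2-3K_{F_c}\cdot Z_c+Z_c^2,
\]
where the intersections on the right are taken on $F_c$. Neither contribution
depends on $m$. This proves the assertion for $c_1^3=-K^3$.

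Write $e$ for the topological Euler characteristic, and $F$ for a general fibre
of $g$. Additivity gives
\[
   e(\tilde W)=3m^2|G|\,e(Y)-2|C_2|\,e(F)+\sum_{c\in C_2}e(Z_c).
\]
The map $q$ has ramification index $3$ along the disjoint divisors $R_c$ and
$\EE_c$, and is \'etale elsewhere. Hence
\[
   |G|\,e(X_m)=e(\tilde W)+2\sum_{c\in C_1}e(R_c)+4\sum_{c\in C_2}e(Z_c).
\]
This proves the assertion for $c_3=e$.

Finally, $c_1c_2=24\chi(\OO)$ on a threefold. The vector bundle
$\varphi_{m*}\OO_C$ on $E$ has rank $3m^2|G|$ and degree $\chi(\OO_C)=-|C_2|$.
Since $p_*\OO_W=g^*\varphi_{m*}\OO_C$, we get
\[
   \chi(\OO_W)=3m^2|G|\,\chi(\OO_Y)-|C_2|\,\chi(\OO_F).
\]
As $H^i(X_m,\OO)=H^i(\tilde W,\OO)^G=H^i(W,\OO)^G$, we have
\[
   |G|\,\chi(\OO_{X_m})=\chi(\OO_W)+\sum_{h\in G\setminus\{1\}}\
   \sum_{i=0}^3(-1)^i\tr\bigl(h\mid H^i(W,\OO)\bigr).
\]
By the holomorphic Lefschetz formula \cite[Theorem~4.6]{AS}, each inner sum is
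determined by the eigenvalues of $h$ along its fixed locus, together with the
characteristic numbers of that locus and of its normal eigenbundles. The fixed
locus of $h$ is the union of those $R_c$ and $Z_c$ for which $h\in\gen{h_c}$. By
the description of the action given above, these data do not depend on $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
The threefolds $X_m$ have the required properties by
Propositions~\ref{prop:ample}, \ref{prop:pi1} and~\ref{prop:chern}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There is an integer $d_0\le d$ such that $\pi_1(X_m)$ has order $d_0$ for
infinitely many $m$. For these $m$, the universal cover $\hat X_m$ is a simply
connected smooth projective threefold with ample canonical class, and its Chern
numbers are $d_0$ times those of $X_m$. The expressions
$8K\cdot c_2-3K^3=3c_1^3-8c_1c_2$ and $c_1c_2-6c_3$ vanish on the ball quotient
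$Y$. By Theorem~\ref{thm:family}, their values on $\hat X_m$ are the constants
\[
   d_0(3b_1-8b_2)\qquad\text{and}\qquad d_0(b_2-6b_3),
\]
while $K_{\hat X_m}^3=d_0(3m^2K_Y^3-b_1)$ tends to infinity.
\end{proof}

\begin{remark}
The constants depend on the choice of $\Gamma'$, and we have not computed them.
We do not know whether the analogue of Theorem~\ref{thm:main} holds in dimension
four or more. Our method would require a compact ball quotient orbifold of that
dimension which is fibred, with simply connected general fibre, over a rational
curve whose induced orbifold structure is Euclidean.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{Arm}
M.~A. Armstrong, The fundamental group of the orbit space of a discontinuous
group, Proc. Cambridge Philos. Soc. 64 (1968), 299--301.

\bibitem{AS}
M.~F. Atiyah, I.~M. Singer, The index of elliptic operators III,
Ann. of Math. 87 (1968), 546--604.

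\bibitem{BHRS}
T.~Bauer, B.~Harbourne, J.~Ro\'e, T.~Szemberg, The Halphen cubics of order two,
Collect. Math. 68 (2017), 339--357.

\bibitem{CKY}
D.~I. Cartwright, V.~Koziarz, S.-K. Yeung, On the Cartwright--Steger surface,
J. Algebraic Geom. 26 (2017), 655--689.

\bibitem{DM}
P.~Deligne, G.~D. Mostow, Monodromy of hypergeometric functions and non-lattice
integral monodromy, Publ. Math. IH\'ES 63 (1986), 5--89.

\bibitem{Der}
M.~Deraux, Forgetful maps between Deligne--Mostow ball quotients,
Geom. Dedicata 150 (2011), 377--389.

\bibitem{Hir58}
F.~Hirzebruch, Automorphe Formen und der Satz von Riemann--Roch, in: Symposium
internacional de topolog\'{\i}a algebraica, Mexico City, 1958, 129--144.

\bibitem{Hir84}
F.~Hirzebruch, Chern numbers of algebraic surfaces: an example,
Math. Ann. 266 (1984), 351--356.

\bibitem{Hunt}
B.~Hunt, Complex manifold geography in dimension 2 and 3,
J. Differential Geom. 30 (1989), 51--153.

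\bibitem{HT99}
J.-M. Hwang, W.-K. To, On Seshadri constants of canonical bundles of compact
complex hyperbolic spaces, Compositio Math. 118 (1999), 203--215.

\bibitem{HT02}
J.-M. Hwang, W.-K. To, Volumes of complex analytic subvarieties of Hermitian
symmetric spaces, Amer. J. Math. 124 (2002), 1221--1246.

\bibitem{Nori}
M.~V. Nori, Zariski's conjecture and related problems,
Ann. Sci. \'Ecole Norm. Sup. (4) 16 (1983), 305--344.

\bibitem{Rob}
D.~J.~S. Robinson, A course in the theory of groups, second edition,
Graduate Texts in Mathematics 80, Springer, 1996.

\bibitem{RU}
X.~Roulleau, G.~Urz\'ua, Chern slopes of simply connected complex surfaces of
general type are dense in $[2,3]$, Ann. of Math. 182 (2015), 287--306.

\bibitem{Som}
A.~J. Sommese, On the density of ratios of Chern numbers of algebraic surfaces,
Math. Ann. 268 (1984), 207--221.

\bibitem{TN}
Y.~Torres-Nova, On the geography of 3-folds via asymptotic behavior of
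invariants, preprint, 2023.

\bibitem{Yau}
S.-T. Yau, Calabi's conjecture and some new results in algebraic geometry,
Proc. Nat. Acad. Sci. USA 74 (1977), 1798--1799.

\end{thebibliography}

\end{document}
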